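\documentclass{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\diffgal}{\operatorname{Gal^\Delta}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\alg}{\mathrm{a}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}

\title{Reconstruction of a field from its full differential Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
An analogue of the Neukirch--Uchida theorem is proved in general
differential Galois theory. Let $K$ be an ordinary differential field
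of characteristic zero whose differential closure is not algebraic
over it. Then the Galois group of the differential closure, as a
topological group, determines the field $K$ and its subfield of
constants. Moreover, every continuous open homomorphism between two
such groups comes from a unique embedding of fields. No finiteness
conditions are imposed on $K$. The same holds for the Liouvillian
closure and the iterated Picard--Vessiot closure, with any finite
number of commuting derivations.
\end{abstract}

\section{Introduction}

A differential field $K$ of characteristic zero has a differential
closure $\overline K$, unique up to isomorphism (Shelah~\cite{Sh},
Kolchin~\cite{Ko}). On this basis Trushin~\cite{Tr} built a Galois
theory for arbitrary systems of algebraic differential equations. The
part of the absolute Galois group is played there by the {\it full
differential Galois group} $\diffgal(\overline K/K)$, and the Galois
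group of every splitting field is a quotient of it. These groups can
be very far from algebraic or profinite groups. For Rosenlicht's
equation $y'=y^3-y^2$ one obtains the group of all permutations of a
countable set (see~\cite{Ro} and~\cite[\S\,8]{Tr}). A correspondence
involving all intermediate fields is available for minimal normal
extensions; see Meretzky and Pillay~\cite{MP}.

It is natural to ask how much this group knows about $K$. For the usual
absolute Galois group this is the basic question of birational
anabelian geometry. Number fields are determined by their absolute
Galois groups (Neukirch~\cite{Ne}, Uchida~\cite{Uc}), and so are all
fields finitely generated over $\Q$ (Pop; see~\cite{Sz}).
Mochizuki~\cite{Mo} proved a version for open homomorphisms, relative
to a sub-$p$-adic ground field. Some restriction on the field is
unavoidable in these theorems. For example, the function fields of all
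complex curves have the same absolute Galois group. Linear
differential equations do not distinguish them either: by Matzat's
conjecture, proved in~\cite{BHHW} and~\cite{FW}, the group of the
universal Picard--Vessiot extension of such a field is a free
proalgebraic group.

We show that the full differential Galois group behaves in the opposite
way. Let $K$ be any ordinary differential field. If $\overline K$ is
algebraic over $K$, the group is just the absolute Galois group. In
every other case {\it the topological group $\diffgal(\overline K/K)$
determines the fields $K\subseteq\overline K$, their constants, all the
intermediate differential fields, and its own action on $\overline K$}
(Theorem~\ref{Isom}). This follows from a stronger statement: {\it
every continuous open homomorphism
$\diffgal(\overline L/L)\to\diffgal(\overline K/K)$ is induced by a
unique embedding of fields $\overline K\to\overline L$}
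(Theorem~\ref{Hom}). In particular, every field of characteristic zero,
given the zero derivation, is determined by a Galois group, and so is
every function field of one variable over its constants
(Corollary~\ref{Classical}). The proof needs only algebraic functions
and quadratures, so the Galois group of the Liouvillian closure already
determines the field.

The closest earlier result known to us is due to Konnerth~\cite{Kn}.
Under a hypothesis on cardinals, he describes the automorphisms of the
automorphism group of a saturated differentially closed field. In that
setting generic solutions are freely available, whereas a differential
closure contains only constrained elements.

Our method is to transport Kummer characters from one group to the
other. The main difficulty is that an open subgroup of a differential
Galois group need not be the stabilizer of a subfield, and nothing
guarantees that a finite quotient comes from an algebraic extension.
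We overcome it by means of the equation $t'/t=s\,x'/x$, where $s$ is an
integral. Its Galois group multiplies $t$ by all rational powers
of~$x$. Thus the infinite tower of radicals of $x$ is visible in a
single orbit, and the Kummer character of $x$ is the difference of two
conjugate characters. The later steps adapt ideas from Bogomolov's
programme in anabelian geometry. Commuting pairs in Galois groups are
used as in~\cite{BT1}, and Lemma~\ref{CdF} is a statement of
Castelnuovo--de Franchis type. The recovery of addition from
multiplication and algebraic dependence through a functional equation
goes back to Bogomolov and Tschinkel~\cite{BT2}; see also Cadoret and
Pirutka~\cite{CP}. We prove all of these steps in the form we need.

The result has two limitations. First, the map that we construct is a
homomorphism of fields. For fields of constants and function fields of
one variable the derivation is then recovered up to a factor, which is
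the best possible. In general we do not know whether the group
determines the derivation up to a factor. Second, with several
derivations we treat only normal extensions that are unions of
differential fields of finite transcendence degree. With one derivation
this is no restriction.

\section{Detailed structure of the paper}

Section~\ref{sec3} fixes the terminology and collects what we use
from~\cite{Tr}. The rest of the text falls into three parts.

The first part is preparatory. Section~\ref{sec4} contains no
derivations and deals with $\ell$-adic characters of Galois groups of
function fields. In Section~\ref{sec5} we construct the equation
mentioned above (Lemma~\ref{Quad}). We also show that a finitely
ramified character with a finite orbit under a differential Galois
group is fixed by this group (Proposition~\ref{Orbit}).

The second part, \S\,\ref{sec6}, is the central one. For an open
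homomorphism of differential Galois groups we prove that it respects
radicals (Proposition~\ref{Radicals}) and then that it respects all
algebraic extensions (Theorem~\ref{Closures}).

In the third part we recover multiplication (Subsection~\ref{sec71})
and addition (Subsection~\ref{sec72}). The main theorems and an example
are in \S\,\ref{sec8}.

\section{Definitions and notation}\label{sec3}

All fields have characteristic zero. A differential field carries a
nonempty finite set $\Delta=\{\delta_1,\ldots,\delta_m\}$ of commuting
derivations. We write $\overline K$ for the differential closure of
$K$, $F^\alg$ for the algebraic closure of a field $F$, and $\Gal(F)$
for $\Gal(F^\alg/F)$.

A {\it normal extension} of $K$ is a differential field $\Omega$ with
$K\subseteq\Omega\subseteq\overline K$ that is stable under all
differential automorphisms of $\overline K$ over $K$. These are the
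splitting fields of~\cite{Tr} (see Proposition~52 there). Let
$G=\diffgal(\Omega/K)$ be the group of differential automorphisms of
$\Omega$ over $K$. The word ``fixes'' always means ``fixes pointwise'',
and $G_Y$ is the subgroup fixing $Y\subseteq\Omega$. We give $G$ the
topology in which the subgroups $G_Y$ with $Y$ finite form a basis of
neighbourhoods of the identity.

A {\it finitely generated subfield} of $\Omega$ is a differential field
$K\langle y\rangle$, where $y$ is a finite tuple. Its algebraic closure
is called a {\it base}.

\begin{definition}
A normal extension $K\subseteq\Omega$ is {\it admissible} if $\Omega$
is algebraically closed and every finitely generated subfield has
finite transcendence degree over $K$. It is {\it rich} if, in addition:
\begin{enumerate}
\item $\Omega$ is not algebraic over $K$;
\item whenever $a_1,\ldots,a_m\in\Omega$ satisfy
$\delta_ia_j=\delta_ja_i$, there exist $s\in\Omega$ and $t\in\Omega^*$
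with $\delta_is=a_i$ and $\delta_it=a_it$ for all $i$.
\end{enumerate}
\end{definition}

In an admissible extension, $K\langle y\rangle$ is finitely generated
over $K$ as a field. Indeed, if $x$ is a transcendence basis, then
$K(y,x,\delta_1x,\ldots,\delta_mx)$ is algebraic over $K(x)$ and hence
is stable under $\Delta$.

\begin{example}\label{RichEx}
The following extensions are admissible and satisfy condition~2), so
each is rich unless it is algebraic over $K$:
\begin{itemize}
\item the union of all differential subfields of $\overline K$ of
finite transcendence degree over $K$, which for $m=1$ is the whole of
$\overline K$;
\item the Liouvillian closure, obtained inside $\overline K$ by
repeatedly adjoining algebraic elements and the elements $s$, $t$ of
condition~2);
\item the iterated Picard--Vessiot closure, obtained by repeatedly
adjoining algebraic elements and solutions of integrable linear
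systems.
\end{itemize}
\end{example}

\begin{proposition}\label{Facts}
Let $K\subseteq\Omega$ be admissible, $F$ a finitely generated
subfield, and $A=F^\alg$.
\begin{enumerate}
\item Every differential $K$-isomorphism between finitely generated
subfields extends to an element of $G$. The fixed field of $G_F$
is~$F$.
\item For $F\subseteq E\subseteq A$, the map $G_E\to\Gal(E)$ is a
continuous open surjection with kernel $G_A$.
\item Let $P$ be an $\Omega$-point of an algebraic variety $V$ over
$A$. Then the orbit $G_AP$ is a dense open subset of an irreducible
Kolchin closed subset of $V(\overline K)$.
\item The constants of $\Omega$ are algebraic over $K$.
\end{enumerate}
\end{proposition}
\begin{proof}
All references are to~\cite{Tr}. The field $\overline K$ is a
differential closure of $F$ and of $A$ (Propositions~32 and~39). By
uniqueness (Corollary~36), differential $K$-isomorphisms between
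subfields of these kinds extend to $\overline K$, and the extensions
preserve $\Omega$. With Proposition~43 this gives~1) and the
surjectivity in~2). If $F_1\supseteq F$ is finitely generated, then
$G_{F_1}$ maps onto $\Gal(F_1)$, hence onto the open subgroup
$\Gal(A\cap F_1)$ of $\Gal(F)$. This proves~2) for $E=F$. The general
case follows because $G_E$ is the full preimage of $\Gal(E)$.

The algebra $A\{P\}$ becomes differentially simple after one element is
inverted (Proposition~30). So the generic points over $A$ form an open
subset of the differential locus of $P$, and they are all conjugate to
$P$. The locus is irreducible since $A$ is algebraically closed. This
proves~3). Finally, $\overline K$ embeds in the field of Theorem~5,
which gives~4).
\end{proof}

\section{Characters of function fields}\label{sec4}

In this section $k\subseteq\Lambda$ are algebraically closed fields
without derivations. We fix a prime $\ell$. In each algebraically
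closed field that occurs we identify $\Z_\ell(1)$ with $\Z_\ell$ by
choosing a generator.

\subsection{Finite classes}

For a field $E$ finitely generated over $k$, let $H(E)$ be the space of
continuous homomorphisms $\Gal(E)\to\Q_\ell$. If $E\subseteq E_1$, then
$\Gal(E_1)\to\Gal(E)$ has open image, so $H(E)\subseteq H(E_1)$. Let
$H(\Lambda/k)$ be the union of the $H(E)$ for $E\subseteq\Lambda$. Its
elements are called {\it classes}. An automorphism $g$ of $\Lambda$
over $k$ acts on classes by $(g\xi)(h)=\xi(g^{-1}hg)$. For an
algebraically closed intermediate field $A$, there is a restriction map
$H(\Lambda/k)\to H(\Lambda/A)$, which kills $H(A/k)$.

Let $D$ be a prime divisor on a smooth model of $E$. The {\it residue}
$\res_D\xi$ is the value of $\xi$ on the standard generator of the
inertia group of $D$. An element $f\in E^*$ has a Kummer class $[f]$,
given by the action on its roots of $\ell$-power order, and
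$\res_D[f]$ is the order of $f$ along $D$. Taking residues on
projective models, we see that
\begin{equation}\label{inj}
\Q_\ell\otimes(\Lambda^*/k^*)\longrightarrow H(\Lambda/k)
\quad\text{is injective.}
\end{equation}

\begin{definition}
A class $\xi\in H(E)$ is {\it finite} if it has nonzero residues along
only finitely many prime divisors of a smooth model of $E$.
\end{definition}

By purity of the branch locus, this means that
$\xi\in H^1(U,\Q_\ell)$ for some smooth model $U$. The notion does not
depend on $E$, since smooth morphisms of models preserve residues.

Let $S$ be a semiabelian variety over $k$, let $P\in S(\Lambda)$, and
let $\eta\in H^1(S,\Q_\ell)$. Then $P^*\eta$ is a finite class,
additive in $P$ and in $\eta$. Denote by $\langle P\rangle$ the
smallest semiabelian subvariety $T$ with $P\in T(\Lambda)+S(k)$. We
call a presentation $\xi=P^*\eta$ {\it reduced} if
$\langle P\rangle=S$ and $\eta$ has nonzero restriction to every
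nonzero semiabelian subvariety.

We use the following standard fact (see~\cite{SS}). A smooth
quasi-projective variety $U$ has a morphism to a semiabelian variety
$\operatorname{Alb}U$ through which every morphism to a semiabelian
variety factors up to translation, and this morphism induces an
isomorphism on $H^1(-,\Q_\ell)$.

\begin{lemma}\label{Pres}
\begin{enumerate}
\item $P^*\eta=0$ if and only if $\eta$ vanishes on $\langle P\rangle$.
\item A finite class $\xi\in H(E)$ has a reduced presentation with
$P\in S(E)$.
\item In a reduced presentation, the isogeny class of $S$ and the field
$k(P)^\alg$ depend only on $\xi$.
\item If $\xi=P^*\eta$ is reduced and $g$ is an automorphism of
$\Lambda$ over $k$, then $g\xi=\xi$ if and only if $gP-P\in S(k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
1) Regard $P$ as a morphism $U\to S$. The induced homomorphism
$\operatorname{Alb}U\to S$ has image $\langle P\rangle$, and a
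surjection of semiabelian varieties is injective on $H^1$.

2) Take $S=\operatorname{Alb}U$ and divide by the largest semiabelian
subvariety on which $\eta$ vanishes.

3) For two reduced presentations put
$T=\langle(P_1,P_2)\rangle\subseteq S_1\times S_2$. Both projections of
$T$ are surjective. By~1), $\eta_1-\eta_2$ vanishes on $T$, so they
have finite kernels.

4) Apply~1) to $g\xi-\xi=(gP-P)^*\eta$.
\end{proof}

The field $k(P)^\alg$ in~3) is called the {\it support} of $\xi$.

\begin{lemma}[``on ramification'']\label{Ram}
Let $A$ be an algebraically closed intermediate field, $g$ an
automorphism of $\Lambda$ over $A$, and $\theta\in H(\Lambda/k)$. If
the class $\xi=g\theta-\theta$ belongs to $H(A/k)$, then it is finite.
\end{lemma}
\begin{proof}
Let $\theta\in H(E)$. Choose $E_0\subseteq A$, finitely generated over
$k$, such that $\xi\in H(E_0)$ and the compositum $E_0\cdot E\cdot gE$
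is regular over $E_0$. Let $Y$, $X$, $Z$ be smooth models of $E_0$,
$E_0\cdot E$, $E_0\cdot E\cdot gE$. After shrinking them, we have a
smooth morphism $X\to Y$ and two smooth morphisms
$p_1,p_2\colon Z\to X$ over $Y$, corresponding to the inclusion and to
$g$. After shrinking $Y$ again, all fibres of $X$ and $Z$ over $Y$ are
nonempty and geometrically irreducible.

The preimages $X_D$ and $Z_D$ of a prime divisor $D\subset Y$ are then
prime divisors, and $p_1^*X_D=p_2^*X_D=Z_D$. Therefore
$$
\res_D\xi=\res_{Z_D}(p_2^*\theta-p_1^*\theta)
=\res_{X_D}\theta-\res_{X_D}\theta=0.
$$
Thus $\xi$ has no residues on $Y$.
\end{proof}

\subsection{Classes supported on curves}

By a {\it curve field} we mean an algebraically closed subfield of
$\Lambda$ of transcendence degree one over $k$.

\begin{lemma}\label{CdF}
Let $W\subseteq H(E)$ be an infinite-dimensional space of finite
classes. Suppose that
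\begin{equation}\label{comm}
\xi(a)\xi'(b)=\xi(b)\xi'(a)
\end{equation}
for all $\xi,\xi'\in W$ and all commuting $a,b\in\Gal(E)$. Then some
class in $W$ has a nonzero residue, and all nonzero classes in $W$ have
the same support, which is a curve field.
\end{lemma}
\begin{proof}
Let $X$ be a smooth model of $E$, and let $\mathcal D$ be the set of
prime divisors of $X$ along which some class in $W$ has a nonzero
residue. Since $H^1(U,\Q_\ell)$ is finite-dimensional for every open
$U\subseteq X$, the set $\mathcal D$ is infinite.

Let $\xi=P^*\eta\in W$ be reduced, with $P\in S(E)$. Let
$D\in\mathcal D$ be a divisor at whose generic point $P$ is defined. A
generator $a$ of the inertia group is central in the decomposition
group of $D$, because $k$ contains the roots of unity. We have
$\xi(a)=0$, and $\xi'(a)\neq0$ for some $\xi'\in W$. By~\eqref{comm},
$\xi$ vanishes on the decomposition group, that is,
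$(P|_D)^*\eta=0$. By Lemma~\ref{Pres}, $P$ is constant on~$D$.

Hence for any two nonzero classes in $W$ the rational map $(P_1,P_2)$
contracts infinitely many divisors to points. On a dense open subset of
$X$ the codimension of its fibres equals the dimension of its image. So
the image has dimension at most one. Neither $P_1$ nor $P_2$ is
constant, and the assertion follows.
\end{proof}

\begin{lemma}[``on three curves'']\label{Three}
Let $\xi_1$, $\xi_2$ and $\xi_3=\xi_1+\xi_2$ be finite classes whose
supports are curve fields. Suppose that the supports of $\xi_1$ and
$\xi_2$ are different and that $\xi_1$ has a nonzero residue. Then
$\xi_1=r[f_1]$ for some $r\in\Q_\ell^*$ and $f_1\in\Lambda^*$. For any
such $r$ we also have $\xi_2=r[f_2]$ with $f_2\in\Lambda^*$.
\end{lemma}
\begin{proof}
Take reduced presentations $\xi_i=P_i^*\eta_i$ with
$P_i\in S_i(\Lambda)$. The class $\eta_1+\eta_2-\eta_3$ vanishes on
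$T=\langle(P_1,P_2,P_3)\rangle$. The projection $T\to S_1\times S_2$ is
surjective, since $P_1$ and $P_2$ are independent over $k$. Its kernel
is finite, since $\eta_3$ vanishes on the identity component of the
kernel. Inverting this isogeny, we obtain an integer $n\geqslant1$ and
homomorphisms $\alpha_i\colon S_i\to S_3$, $i=1,2$, such that
$$
nP_3\equiv\alpha_1P_1+\alpha_2P_2\pmod{S_3(k)},\qquad
n\eta_i=\alpha_i^*\eta_3 .
$$
In particular, the $\alpha_i$ have finite kernels. So the locus $C_i$
of $\alpha_iP_i$ is a curve, and the closure of $C_1+C_2$ is a curve as
well. All translates $C_1+c$ with $c\in C_2$ therefore coincide. It
follows that $C_1$ and $C_2$ are cosets of the same one-dimensional
subgroup, and this subgroup is $\langle P_3\rangle=S_3$.

We have $\xi_i=(\alpha_iP_i)^*(\eta_3/n)$. If $S_3$ were an elliptic
curve, $\xi_1$ would have no residues. Hence $S_3$ is the
multiplicative group, and $\xi_i=r[f_i]$ with a common $r$.
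By~\eqref{inj}, $\xi_1$ determines $r$ up to a rational factor. Such a
factor can be absorbed in $f_2$, since $\Lambda^*$ is divisible.
\end{proof}

\section{Two properties of differential Galois groups}\label{sec5}

\begin{lemma}[``on two quadratures'']\label{Quad}
Let $K\subseteq\Omega$ be rich, $F$ a finitely generated subfield, and
$x\in F$ transcendental over $K$. Then there exist $s,t\in\Omega$,
algebraically independent over $F$, such that
$$
\delta s\in F,\qquad \frac{\delta t}{t}=s\,\frac{\delta x}{x}
\qquad(\delta\in\Delta).
$$
If $w\in\Omega$ and $w^n=x^j$ with $n\geqslant1$, $j\in\Z$, then some
element of $G_F$ sends $t$ to $wt$.
\end{lemma}
\begin{proof}
By Proposition~\ref{Facts} there is $\partial\in\Delta$ with
$\partial x\neq0$. Choose a finitely generated normal $K$-algebra $R$
with field of fractions $F$. After inverting one element we may assume
that $R$ is stable under $\partial$ and contains $x$ and
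$1/\partial x$. Since $x$ is transcendental, $x-c$ is not invertible in
$R$ for some $c\in\Q$. Let $\mathfrak p$ be a prime of height one
containing $x-c$. As $\partial(x-c)$ is a unit, $x-c$ is a uniformizer
of $R_{\mathfrak p}$. So $\partial$ preserves $R_{\mathfrak p}$ and
increases the order of every pole at $\mathfrak p$ by one. The equation
$\partial u=\partial x/(x-c)$ therefore has no solution in $F$. Taking
traces shows that it has none in $F^\alg$.

The systems $\delta s=\delta x/(x-c)$ and $\delta t/t=s\,\delta x/x$
satisfy the compatibility conditions, so they have solutions in
$\Omega$. We have just seen that $s$ is transcendental over $F$. If $t$
were algebraic of degree $d$ over $F(s)$, its norm $u$ would satisfy
$\partial u/u=d\,s\,\partial x/x$. This is impossible: since
$\partial s\in F$, the logarithmic derivative of an element of $F(s)^*$
has degree at most zero in $s$.

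Finally, $s\mapsto s+j/n$, $t\mapsto wt$ defines a differential
automorphism of $F(w,s,t)$ over $F(w)$. It extends to $\Omega$ by
Proposition~\ref{Facts}.
\end{proof}

\begin{proposition}\label{Orbit}
Let $L\subseteq\Lambda$ be an admissible extension with group $\Gamma$,
and let $k\subseteq A$ be bases in $\Lambda$. If a finite class
$\xi\in H(\Lambda/k)$ has a finite orbit under $\Gamma_A$, then it is
fixed by $\Gamma_A$.
\end{proposition}
\begin{proof}
Let $\xi=P^*\eta$ be reduced, with $P\in S(\Lambda)$. By
Lemma~\ref{Pres}, $g\mapsto gP-P$ is a homomorphism from the stabilizer
of $\xi$ in $\Gamma_A$ to $S(k)$. Let $\Sigma$ be its image, and let
$D$ be the Kolchin closure of $\Sigma$ in $S(\overline L)$.

The orbit $O=\Gamma_AP$ is a finite union of cosets of $\Sigma$. So its
closure is a finite union of cosets of $D$. By Proposition~\ref{Facts}
this closure is irreducible and $O$ is open in it. Hence the closure is
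$P+D$, the group $D$ is irreducible, and $O-P$ is open and dense in
$D$. Any two translates of $O-P$ in $D$ meet, so $D=O-O$. Consequently
$\Sigma$ has finite index in $D$.

Since $\Lambda$ is admissible, a generic point of $D$ generates a
differential field of finite transcendence degree. Multiplication by
$n\geqslant 1$ is a finite morphism of $S$, so the closed subgroup $nD$
has the same finite dimension as $D$, and $nD=D$. A divisible group has
no proper subgroups of finite index. Thus $D=\Sigma\subseteq S(k)$, and
$\xi$ is fixed by Lemma~\ref{Pres}.
\end{proof}

\section{Open homomorphisms}\label{sec6}

In \S\S\,\ref{sec6} and~\ref{sec7} we fix a rich extension
$K\subseteq\Omega$ with group $G$, an admissible extension
$L\subseteq\Lambda$ with group $\Gamma$, and a continuous open
homomorphism
$$
\varphi\colon\Gamma\to G .
$$
The fields $K$ and $L$ may have different numbers of derivations. The
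group $\Gamma$ now acts on both $\Lambda$ and $\Omega$, and for
$x\in\Omega$ we write $gx$ instead of $\varphi(g)x$. All bases are
taken in $\Lambda$.

By continuity, each finite subset of $\Omega$ is fixed by $\Gamma_y$
for some finite tuple $y$ in $\Lambda$. By openness, for each finitely
generated $E\subseteq\Lambda$ there is a finitely generated
$F\subseteq\Omega$ with $G_F\subseteq\varphi(\Gamma_E)$.

\begin{lemma}\label{Pigeon}
Let $E\subseteq\Lambda$ be finitely generated and $A=E^\alg$. Then the
$\Gamma_E$-orbit of a finite tuple in $\Omega$ consists of finitely
many $\Gamma_A$-orbits.
\end{lemma}
\begin{proof}
The stabilizer of the tuple is open in $\Gamma_E$. Its image in the
compact group $\Gamma_E/\Gamma_A=\Gal(E)$ is open, hence of finite
index.
\end{proof}

\subsection{Radicals}

The passage to a subsequence in the next proof is a device familiar
from stability theory.

\begin{proposition}\label{Radicals}
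For every $x\in\Omega^*$ there is a base $A$ such that $\Gamma_A$ fixes
all roots of $x$ of all orders.
\end{proposition}
\begin{proof}
Every element of $\Omega^*$ is a quotient of two elements
transcendental over $K$, so we may assume that $x$ is transcendental.
Choose $F\ni x$ with $G_F\subseteq\varphi(\Gamma)$, and take $t$ from
Lemma~\ref{Quad}. Let $w_n^{n!}=x$, and let $\zeta_n$ be a primitive
root of unity of order $n!$. There are $g_n,h_n\in\Gamma$ with
$g_nt=w_nt$ and $h_nt=\zeta_nt$.

Choose a tuple $y$ in $\Lambda$ such that $\Gamma_y$ fixes $t$, and put
$y_n=(y,g_ny,h_ny)$. Then $\Gamma_{y_n}$ fixes $w_n$ and $\zeta_n$.
Moreover,
$$
\trdeg\bigl(L\langle y_n\rangle/L\bigr)\leqslant
3\trdeg\bigl(L\langle y\rangle/L\bigr)
$$
for all $n$. Let $d$ be the least integer such that, for some finitely
generated $E\subseteq\Lambda$, the set
$$
I=\{\,n\mid\trdeg(E\langle y_n\rangle/E)=d\,\}
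$$
is infinite. Fix such an $E$ and put $A=E^\alg$. If $E_1\supseteq E$ is
finitely generated, then by minimality
$\trdeg(E_1\langle y_n\rangle/E_1)=d$ for all but finitely many
$n\in I$. For these $n$ the fields $A\langle y_n\rangle$ and
$A\cdot E_1$ are algebraically independent over $A$, and hence linearly
disjoint over $A$.

Now let $g\in\Gamma_A$ and let $w$ be a root of $x$. Choose a tuple $z$
in $\Lambda$ such that $\Gamma_z$ fixes $w$. Choose $n$ as above for
$E_1=E\langle z,gz\rangle$, so large that $w\in\Q(w_n,\zeta_n)$. By
linear disjointness, the identity of $A\langle y_n\rangle$ and the map
$g\colon A\langle z\rangle\to A\langle gz\rangle$ combine into a
differential isomorphism. By Proposition~\ref{Facts} there is
$h\in\Gamma$ with $hy_n=y_n$ and $hz=gz$. Then $gw=hw=w$.
\end{proof}

Call a base $k$ {\it sufficient} if $\Gamma_k$ fixes the roots of unity
in $\Omega$. Such bases exist by the case $x=1$, and a base containing
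a sufficient one is sufficient.

Let $k$ be sufficient. A class in $H(\Lambda/k)$ gives a character of
an open subgroup of $\Gamma_k$. By part~2) of Proposition~\ref{Facts},
the class is determined by the germ of this character at the identity.
On the other hand, an element $x\in\Omega^*$ has a Kummer character on
its stabilizer in $\Gamma_k$. Take a finitely generated
$E\subseteq\Lambda$ so large that $E^\alg\supseteq k$, that $\Gamma_E$
fixes $x$, and that $\Gamma_{E^\alg}$ fixes all roots of $x$. Then the
Kummer character of $x$ on $\Gamma_{k\cdot E}$ descends to
$\Gal(k\cdot E)$. It thus defines a class $\kappa_k(x)$. We obtain a
homomorphism
$$
\kappa_k\colon\Omega^*\to H(\Lambda/k),\qquad
\kappa_k(gx)=g\kappa_k(x)\quad(g\in\Gamma_k).
$$
For a base $A\supseteq k$, the restriction of $\kappa_k(x)$ to
$H(\Lambda/A)$ is $\kappa_A(x)$.

\begin{proposition}\label{Finite}
All the classes $\kappa_k(x)$ are finite.
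\end{proposition}
\begin{proof}
Again we may assume that $x$ is transcendental over $K$. Take $E$ as
above and put $A=E^\alg$, so that $\kappa_k(x)\in H(A/k)$. Choose
$F\ni x$ with $G_F\subseteq\varphi(\Gamma_E)$, and take $t$ from
Lemma~\ref{Quad}. The elements $x^it$, $i\in\Z$, lie in one
$\Gamma_E$-orbit. By Lemma~\ref{Pigeon} two of them are conjugate under
$\Gamma_A$. Since $\Gamma_A$ fixes $x$, we get $g\in\Gamma_A$ and
$n\neq0$ with $gt=x^nt$. Then
$$
n\,\kappa_k(x)=g\kappa_k(t)-\kappa_k(t),
$$
and Lemma~\ref{Ram} applies.
\end{proof}

\subsection{Algebraic closures}

We next find elements on which $\kappa$ is far from zero.

\begin{definition}
Let $A=E^\alg$ be a sufficient base, with $E$ finitely generated. Let
$F\subseteq\Omega$ be finitely generated, with
$G_F\subseteq\varphi(\Gamma_E)$. An element $s\in\Omega$ is {\it free
over $(A,F)$} if $s\notin F^\alg$ and $\delta s\in F$ for all
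$\delta\in\Delta$.
\end{definition}

By Lemma~\ref{Quad}, such $F$ and $s$ exist for every sufficient base
$A$, and $F$ can be made to contain any given finite set.

\begin{proposition}\label{Free}
If $s$ is free over $(A,F)$, then the classes $\kappa_A(s-a)$,
$a\in F^\alg$, are linearly independent over $\Q_\ell$ modulo the span
of the classes $\kappa_A(b)$, $0\neq b\in F^\alg$.
\end{proposition}
\begin{proof}
Suppose that
$\sum r_i\kappa_A(s-a_i)+\sum r_j'\kappa_A(b_j)=0$, with distinct
$a_i$. Let $U$ be the subgroup of $\Gamma_E$ that fixes $F^\alg(s)$.
For $f\in F^\alg(s)^*$ let $c_f$ be the Kummer character of $f$ on $U$,
and put $c=\sum r_ic_{s-a_i}$. The characters $c_{b_j}$ vanish. So our
relation gives an open subgroup $B\subseteq\Gamma_E$ such that
$$
c=0\quad\text{on }U\cap B\cap\Gamma_A .
$$

Let $e$ be a tuple consisting of the $a_i$ and of generators of $F$.
The tuples $(e,s+n)$, $n\in\Z$, are conjugate under $G_F$, hence under
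$\Gamma_E$. By Lemma~\ref{Pigeon} there is $g\in\Gamma_A$ that fixes
$e$ and sends $s$ to $s+n$ with $n\neq0$. This element normalizes $U$.
Put $B_1=B\cap gBg^{-1}$. Since $\Gamma_A$ is normal in $\Gamma_E$, for
$h\in U\cap B_1$ we have
$$
h^{-1}g^{-1}hg\in U\cap B\cap\Gamma_A ,
$$
and so $c(g^{-1}hg)=c(h)$. As $g$ fixes the roots of unity,
$c_f(g^{-1}hg)=c_{gf}(h)$. Therefore
$$
\sum r_i\,(c_{s+n-a_i}-c_{s-a_i})=0\quad\text{on }U\cap B_1 .
$$

The group $\varphi(U\cap B_1)=G_{F^\alg(s)}\cap\varphi(B_1)$ is open in
$G_{F^\alg(s)}$, so it maps onto an open subgroup of
$\Gal(F^\alg(s))$. Hence the same relation holds between the usual
Kummer classes of the rational function field $F^\alg(s)$. Taking
residues, we find that the finitely supported function $a_i\mapsto r_i$
on $F^\alg$ is invariant under translation by $n$. So it is zero.
\end{proof}

\begin{theorem}\label{Closures}
For every finitely generated $F_0\subseteq\Omega$ there is a base $A$
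such that $\Gamma_A$ fixes $F_0^\alg$.
\end{theorem}
\begin{proof}
Take a sufficient base $k$, a field $F\supseteq F_0$, and an element
$s$ free over $(k,F)$. By continuity there is a base $A\supseteq k$
such that $\Gamma_A$ fixes $F(s)$. Let $a\in F^\alg$. Its
$\Gamma_A$-orbit is finite, and hence so is the orbit of
$\kappa_k(s-a)$. By Propositions~\ref{Finite} and~\ref{Orbit} this
class is fixed. Thus $\kappa_k(s-ga)=\kappa_k(s-a)$ for all
$g\in\Gamma_A$, and Proposition~\ref{Free} gives $ga=a$.
\end{proof}

\section{Reconstruction of the field}\label{sec7}

By Theorem~\ref{Closures} we can choose a base $k$ such that $\Gamma_k$
fixes $\Q^\alg\subseteq\Omega$. We keep it throughout this section and
write $\kappa=\kappa_k$.

\subsection{Multiplication}\label{sec71}

\begin{definition}
An element $x\in\Omega\setminus\Q$ is {\it generic} if the classes
$\kappa(x-c)$, $c\in\Q$, are linearly independent over $\Q_\ell$.
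\end{definition}

\begin{lemma}\label{Generic}
\begin{enumerate}
\item If $x$ is generic, then the classes $\kappa(x-c)$, $c\in\Q$, have
a common support $Z_x$, which is a curve field. At least one of them
has a nonzero residue.
\item Let $s$ be free over $(A,F)$, where $A\supseteq k$. Then every
nonconstant fractional linear function $x$ of $s$ with coefficients in
$F$ is generic, and $Z_x\not\subseteq A$.
\end{enumerate}
\end{lemma}
\begin{proof}
1) Since $\kappa$ kills algebraic numbers, $x$ is transcendental over
$\Q$. By Theorem~\ref{Closures} there is a finitely generated
$E\subseteq\Lambda$ with $E^\alg\supseteq k$ such that $\Gamma_E$ fixes
$x$ and $\Gamma_{E^\alg}$ fixes $\Q(x)^\alg$. The action on
$\Q(x)^\alg$ gives a continuous homomorphism
$$
\Gal(k\cdot E)\to\Gal(\Q^\alg(x)),
$$
through which all the $\kappa(x-c)$ factor. The group on the right has
cohomological dimension one, so its closed abelian subgroups are
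procyclic. Hence the span of these classes satisfies~\eqref{comm}, and
Lemma~\ref{CdF} applies.

2) The functions $x-c$ are multiplicatively independent in
$F^\alg(s)^*$ modulo $(F^\alg)^*$. By Proposition~\ref{Free} the
classes $\kappa_A(x-c)$ are linearly independent. So the $\kappa(x-c)$
are linearly independent and do not lie in $H(A/k)$.
\end{proof}

\begin{proposition}\label{Mult}
There exist $r\in\Q_\ell^*$ and a homomorphism
$\pi\colon\Omega^*\to\Lambda^*/k^*$ such that $\kappa(x)=r[\pi(x)]$ for
all $x\in\Omega^*$.
\end{proposition}
\begin{proof}
By Lemma~\ref{Generic}, generic elements exist. Subtracting a rational
number from one of them, we obtain a generic $x_0$ such that
$\kappa(x_0)$ has a nonzero residue.

Let $x\in\Omega^*$. Take $s$ free over $(A,F)$, where
$A\supseteq Z_{x_0}$ and $x_0,x\in F$. The elements $s$, $x_0s$, $xs$,
$x_0xs$ are generic, and their curve fields differ from $Z_{x_0}$.
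Apply Lemma~\ref{Three} with $\xi_1=\kappa(x_0)$, first to
$\xi_2=\kappa(s)$ and then to $\xi_2=\kappa(xs)$. We get
$\kappa(x_0)=r[f]$, and we fix this $r$ once and for all. We also get
that $\kappa(s)$ and $\kappa(xs)$ lie in $r[\Lambda^*]$. Hence so does
$\kappa(x)$. By~\eqref{inj}, the element $\pi(x)$ is unique, so $\pi$
is a homomorphism.
\end{proof}

We regard $\pi(x)$ as a subset of $\Lambda$, namely a one-dimensional
$k$-subspace with zero removed. The group $\Lambda^*/k^*$ is uniquely
divisible, so we are free to replace $(\pi,r)$ by $(\pi^q,r/q)$ with
$q\in\Q^*$.

\subsection{Addition}\label{sec72}

Below, $\dlog f=df/f$ is computed in the module of K\"ahler
differentials of $\Lambda$ over $k$. We use the following remark.
Suppose that $f$ and $g$ lie in a curve field, $g\notin k$, and
$\dlog f=\lambda\dlog g$ with $\lambda\in k$. Then comparison of
residues shows that $\lambda\in\Q$, and $f\in k^*g^\lambda$.

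\begin{proposition}\label{Lines}
The pair $(\pi,r)$ can be chosen so that
$\pi(1+x)\subseteq k+k\,\pi(x)$ for every generic $x$.
\end{proposition}
\begin{proof}
Let $x$ be generic. Take $s$ free over $(A,F)$, where $A\supseteq Z_x$
and $x\in F$. Choose
$$
X\in\pi(x),\quad X_1\in\pi(1+x),\quad Y\in\pi(s),\quad
Y_1\in\pi(1+s),\quad R\in\pi(x-s).
$$
Since $Z_x\neq Z_s$, the forms $\dlog X_1$ and $\dlog Y_1$ are linearly
independent over $\Lambda$. Write
$$
\dlog X=(1+\alpha)\dlog X_1,\qquad \dlog Y=(1+\beta)\dlog Y_1,
$$
with $\alpha\in Z_x$ and $\beta\in Z_s$. If $\alpha$ were in $k$, the
classes $\kappa(x)$ and $\kappa(1+x)$ would be proportional. So
$\alpha\notin k$, and likewise $\beta\notin k$.

The elements $u=x/s$ and $v=(1+x)/(1+s)$ are generic. As
$u-1=(x-s)/s$ and $v-1=(x-s)/(1+s)$, we have $X/Y,\,R/Y\in Z_u$ and
$X_1/Y_1,\,R/Y_1\in Z_v$. Hence
$$
\dlog R=\lambda\dlog X+(1-\lambda)\dlog Y
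=\mu\dlog X_1+(1-\mu)\dlog Y_1
$$
with $\lambda\in Z_u$ and $\mu\in Z_v$. This gives
$\lambda(1+\alpha)=\mu$ and $(1-\lambda)(1+\beta)=1-\mu$. Adding these
equations, we obtain
$$
\lambda\alpha+(1-\lambda)\beta=0 .
$$
Thus $\lambda\neq0$ and $\alpha/\beta\in Z_u$. Consequently
$$
\dlog\alpha-\dlog\beta=-q\,(\dlog X-\dlog Y)
$$
for some $q\in\Lambda$. By linear independence,
$\dlog\alpha=-q\dlog X$ and $\dlog\beta=-q\dlog Y$. So
$q\in Z_x\cap Z_s=k$. By the remark, $q\in\Q^*$ and $\alpha=cX^{-q}$
with $c\in k^*$. Then
$$
q\dlog X_1=\frac{q\dlog X}{1+cX^{-q}}=\dlog(X^q+c),
$$
that is, $X_1^q\in k^*(X^q+c)$.

The number $q$ is determined by $x$ alone, and also by $s$ alone. The
same $s$ can be used for any two generic elements. Hence $q$ does not
depend on $x$, and it remains to replace $\pi$ by $\pi^q$.
\end{proof}

Fix this choice of $(\pi,r)$. Suppose that $a/b$ is generic. Then
$\pi(a)$, $\pi(b)$, $\pi(a+b)$ are distinct and lie in a
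two-dimensional $k$-subspace. Therefore:
\begin{equation}\label{line}
\text{for each }\tilde a\in\pi(a)\text{ there is a unique }
\tilde b\in\pi(b)\text{ with }\tilde a+\tilde b\in\pi(a+b).
\end{equation}

\begin{proposition}\label{Add}
There is an embedding of fields $\sigma\colon\Omega\to\Lambda$ such
that $\kappa(x)=r[\sigma x]$ for all $x\in\Omega^*$.
\end{proposition}
\begin{proof}
Let $F_0\subseteq\Omega$ be a finitely generated subfield containing a
generic element. Then $\pi$ takes infinitely many values on $F_0^*$.
By a {\it lifting} we mean an additive map $\tau\colon F_0\to\Lambda$
with $\tau(a)\in\pi(a)$ for all $a\neq0$.

We first construct a lifting. Choose a base $A\supseteq k$ such that
$\Gamma_A$ fixes $F_0^\alg$. For $a\in F_0^*$ we have $\kappa_A(a)=0$,
so $\pi(a)\subseteq A$. Take $s$ free over $(A,F)$ with
$F\supseteq F_0$, and take $Y\in\pi(s)$. Then $Y\notin A$. Put
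$\tau(0)=0$. For $a\neq0$, use~\eqref{line} to define
$\tau(a)\in\pi(a)$ by the condition $Y+\tau(a)\in\pi(s+a)$.

Let $a,b\in F_0^*$. Since $(s+a)/b$ is generic, there is
$\tilde b\in\pi(b)$ with
$$
Y+\tau(a)+\tilde b\in\pi(s+a+b)=k^*\bigl(Y+\tau(a+b)\bigr).
$$
As $Y\notin A$, it follows that $\tau(a+b)=\tau(a)+\tilde b$. By
symmetry,
$$
\tau(a+b)-\tau(a)-\tau(b)\in k\,\pi(a)\cap k\,\pi(b).
$$
This proves additivity when $\pi(a)\neq\pi(b)$. If $\pi(a)=\pi(b)$,
choose $c\in F_0^*$ with $\pi(c)\neq\pi(b)$, and also with
$\pi(c)\neq\pi(a+b)$ if $a+b\neq0$. Then
$\tau(b+c)=\tau(b)+\tau(c)$ does not lie in $k\,\pi(a)$. Hence
$$
\tau(a+b)+\tau(c)=\tau(a+b+c)=\tau(a)+\tau(b+c)
=\tau(a)+\tau(b)+\tau(c).
$$
So $\tau$ is a lifting.

Any two liftings differ by a factor in $k^*$. Indeed, let $\lambda(a)$
be the ratio of their values at $a$. If $\pi(a)\neq\pi(b)$, additivity
gives $\lambda(a)=\lambda(a+b)=\lambda(b)$. Since $\pi$ is not
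constant, $\lambda$ is constant.

Let $\sigma$ be the unique lifting with $\sigma(1)=1$. For
$a\in F_0^*$, the map $b\mapsto\sigma(ab)/\sigma(a)$ is again such a
lifting, so $\sigma$ is multiplicative. By uniqueness, the maps
obtained for different $F_0$ agree, and together they give the required
embedding.
\end{proof}

\section{Homomorphisms and isomorphisms of Galois groups}\label{sec8}

\begin{theorem}\label{Hom}
Let $K\subseteq\Omega$ be a rich extension and $L\subseteq\Lambda$ an
admissible extension. For every continuous open homomorphism
$$
\varphi\colon\diffgal(\Lambda/L)\to\diffgal(\Omega/K)
$$
there is a unique embedding of fields $\sigma\colon\Omega\to\Lambda$
such that
\begin{equation}\label{equiv}
\sigma\circ\varphi(g)=g\circ\sigma\quad
\text{for all }g\in\diffgal(\Lambda/L).
\end{equation}
It maps $K$ into $L$.
\end{theorem}
\begin{proof}
Call an embedding $\sigma$ {\it compatible} if there exist a sufficient
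base $k$ and $r\in\Q_\ell^*$ such that $\kappa_k(x)=r[\sigma x]$ for
all $x\in\Omega^*$. This relation persists when $k$ is enlarged. A
compatible embedding exists by Proposition~\ref{Add}.

We show that there is only one. Let $\sigma_1$ and $\sigma_2$ be
compatible, with a common base $k$. Since $\kappa_k\neq0$ by
Proposition~\ref{Free}, the subfield $\sigma_1^{-1}(k)$ of $\Omega$ is
proper. Take $x$ outside it and put $X_i=\sigma_ix$. Then
$$
r_1[X_1]=r_2[X_2]\neq0,\qquad r_1[1+X_1]=r_2[1+X_2].
$$
By~\eqref{inj}, the number $q=r_1/r_2$ is rational, and
$$
\dlog X_2=q\dlog X_1\neq0,\qquad \dlog(1+X_2)=q\dlog(1+X_1).
$$
Comparing these equations gives $X_2/(1+X_2)=X_1/(1+X_1)$, so
$X_1=X_2$. The complement of a proper subfield generates $\Omega$.
Hence $\sigma_1=\sigma_2$.

Let $\sigma$ be the compatible embedding and let $g\in\Gamma$. Let
$\chi,\chi'\in\Z_\ell^*$ describe the action of $g$ on $\Z_\ell(1)$ in
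$\Omega$ and in $\Lambda$. Conjugating the relation
$\kappa_k(x)=r[\sigma x]$ by $g$, we obtain
$$
\kappa_{gk}(gx)=r\,\chi\,(\chi')^{-1}\,[g\sigma x]
\quad\text{in }H(\Lambda/gk).
$$
So $g\circ\sigma\circ\varphi(g)^{-1}$ is compatible and therefore
equals $\sigma$. This proves~\eqref{equiv}.

Conversely, an embedding satisfying~\eqref{equiv} carries the roots of
$x$ to the roots of $\sigma x$ equivariantly, so it is compatible. This
proves uniqueness. Finally, $\sigma(K)$ is fixed by $\Gamma$ and hence
lies in $L$.
\end{proof}

\begin{theorem}\label{Isom}
Let $K\subseteq\Omega$ and $L\subseteq\Lambda$ be rich extensions; for
instance, let them be non-algebraic differential closures of ordinary
differential fields. Then every isomorphism of topological groups
$\varphi\colon\diffgal(\Lambda/L)\to\diffgal(\Omega/K)$ has the form
$g\mapsto\sigma^{-1}g\sigma$ for a unique isomorphism of fields
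$\sigma\colon\Omega\to\Lambda$. This isomorphism maps $K$ onto $L$,
intermediate differential fields onto intermediate differential fields,
and the constants of $\Omega$ onto the constants of $\Lambda$.
\end{theorem}
\begin{proof}
Let $\sigma$ and $\sigma'$ correspond to $\varphi$ and $\varphi^{-1}$.
Their two composites correspond to the identity homomorphisms, so by
uniqueness they are the identity maps. Thus $\sigma$ is bijective and
$\sigma(K)=L$.

A finitely generated subfield $F$ is the fixed field of $G_F$. So
$\sigma(F)$ is the fixed field of $\varphi^{-1}(G_F)$ and is a
differential field. Taking unions, we get the same for every
intermediate differential field.

It remains to describe the constants in terms preserved by $\sigma$ and
$\sigma'$. We claim that $c\in\Omega^*$ is a constant if and only if
there exist an intermediate differential field $M\ni c$, an element $t$
transcendental over $M$ such that $M(t)$ is a differential field, and
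$g\in G_M$ with $gt=ct$.

If $c$ is a constant, apply Lemma~\ref{Quad} with $F\ni c$ and take
$M=F(s)$. The map $t\mapsto ct$ is a differential automorphism of
$M(t)$, and it extends to $\Omega$. Conversely, let $\delta t/t=R(t)$
with $R$ a rational function over $M$. Applying $g$, we get
$R(ct)=R(t)+\delta c/c$. The Laurent expansions of $R(ct)$ and $R(t)$
at $t=0$ have the same constant term, so $\delta c=0$.
\end{proof}

In particular, the subgroups that correspond to intermediate
differential fields are determined by the topological group alone, and
so are the normal subgroups that correspond to splitting subfields. The
condition that the extensions are not algebraic cannot be dropped,
since all differentially closed fields have trivial full Galois group.

\begin{corollary}\label{Classical}
Let $K$ and $L$ be ordinary differential fields. Suppose that each of
them either consists of constants or is a function field of one
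variable over its constants. Then $\diffgal(\overline K/K)$ and
$\diffgal(\overline L/L)$ are isomorphic topological groups if and only
if there is an isomorphism of fields $K\to L$ that carries the
derivation of $K$ to a multiple of the derivation of $L$ by an element
of $L^*$.
\end{corollary}
\begin{proof}
The differential closures are not algebraic. Over a field of constants
the equation $y'=1$ has no algebraic solution. Over a function field
the same holds for an equation $y'=x'/(x-c)$, by the first paragraph of
the proof of Lemma~\ref{Quad}. So if the groups are isomorphic,
Theorem~\ref{Isom} gives an isomorphism $K\to L$ preserving the
constants. Two nonzero derivations of a function field of one variable
over its constants are proportional.

Conversely, multiplying the derivation by an element of $L^*$ changes
neither differential ideals nor differential homomorphisms of
$L$-algebras. So it changes neither the differential closure nor its
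group.
\end{proof}

\begin{example}
Let $X$ and $Y$ be smooth projective curves over $\Q^\alg$. Equip their
function fields with nonzero derivations, and let $G(X)$ and $G(Y)$ be
the full differential Galois groups. The absolute Galois groups of the
two fields are isomorphic, and so are the groups of their universal
Picard--Vessiot extensions. However, $G(X)\cong G(Y)$ if and only if
$Y$ is isomorphic to a conjugate of $X$ under $\Gal(\Q)$. For elliptic
curves this means that their $j$-invariants have the same minimal
polynomial.

By Theorem~\ref{Hom}, a continuous open homomorphism $G(Y)\to G(X)$
gives a nonconstant map from $Y$ to a conjugate of $X$. Conversely,
such a map identifies $G(Y)$ with an open subgroup of $G(X)$. In
particular, the group of the projective line has no continuous open
homomorphism to the group of a curve of positive genus. The same
statements hold with the Liouvillian closure in place of the
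differential closure.
\end{example}

\end{document}
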